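\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand\AAA{{\mathcal A}}
\newcommand\CC{{\mathcal C}}
\newcommand\KK{{\mathcal K}}
\newcommand\LL{{\mathcal L}}
\newcommand\NN{{\mathcal N}}
\newcommand\OO{{\mathcal O}}
\newcommand\TT{{\mathcal T}}
\newcommand\UU{{\mathcal U}}
\newcommand\WW{{\mathcal W}}
\newcommand\Gb{{\overline G}}

\begin{document}

\title[Pattern Rigidity in Hyperbolic Groups]{Pattern Rigidity in Hyperbolic Groups:\\ Generic Patterns and Variable Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

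\begin{abstract}
Let $G$ be any one-ended hyperbolic group. We show that $G$ has an open dense set of geodesics $\OO$ such that pattern rigidity holds for every almost malnormal quasiconvex subgroup of infinite index carrying a geodesic of $\OO$: all pattern-preserving quasi-isometries are realized by automorphisms of a single locally finite graph. Moreover:\\
1) The pattern of a random element of $G$ is rigid. So is the pattern of almost every closed geodesic in a closed manifold of \emph{variable} negative curvature.\\
2) If the geodesic current of $w\in G$ lies in a certain open dense set, then the only quasi-isometries preserving the pattern of $w$ are the elements of $G$.\\
3) A group of quasi-isometries containing $G$ is uniform if and only if it preserves a geodesic current of full support.\\
We deduce quasi-isometric rigidity for generic cyclic amalgams. The proofs replace differentiation at infinity by an energy that the pattern makes invariant.
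\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of Results}
Gromov's program \cite{Gr93} asks how much of a finitely generated group can be seen in its large-scale geometry. When a group is glued together from hyperbolic pieces, a quasi-isometry of the whole often restricts to quasi-isometries of the pieces, and these must respect the cosets along which the gluing takes place. The principle that such a constraint turns quasi-isometries into isometries is called \emph{pattern rigidity} \cite{MSW}.

Let $G$ be a hyperbolic group and $H$ an infinite quasiconvex subgroup of infinite index. The \emph{symmetric pattern} $\LL_H$ is the set of $G$-translates of the limit set of $H$. A quasi-isometry of $G$ is \emph{pattern-preserving} if its boundary map permutes $\LL_H$. We write $PP(G,H)$ for the group of these boundary maps. It contains the image $\Gb$ of $G$ in $\Homeo(\partial G)$, which is the quotient of $G$ by a finite normal subgroup. A quasi-isometry $G'\to G$ \emph{pairs} $(G',H')$ with $(G,H)$ if its boundary map carries $\LL_{H'}$ onto $\LL_H$. By \cite[Theorem 3.5]{Mj08}, every uniformly proper bijection of patterns arises from such a map.

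\begin{question}\label{motivation}
(a) Does $G$ act geometrically on a space in which every pattern-preserving quasi-isometry is at bounded distance from an isometry?\\
(b) Is every quasi-isometry pairing $(G',H')$ with $(G,H)$ induced by an abstract commensuration?
\end{question}

For uniform lattices in real hyperbolic space of dimension at least three, the answers are affirmative. Schwartz \cite{Sch} treated cyclic $H$. Biswas and Mj \cite{BiMj} treated codimension one duality subgroups and odd-dimensional Poincar\'e duality subgroups, in all rank one symmetric spaces. Biswas \cite{Bi} completed the real hyperbolic case. These proofs differentiate the boundary map and then work with linear maps. Neither step is available in variable negative curvature, a difficulty pointed out by Schwartz and taken up in \cite{Mj12}, where (b) is posed for general hyperbolic groups. For two-ended $H$, part (a) is Question 1 of Cashen and Martin \cite{CMar}, under the necessary assumption that $G$ has no elementary virtual splitting relative to $H$.

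Outside symmetric spaces, the known results that make use of the pattern rest on separation properties. They cover filling curves on surfaces \cite{KK}, filling subgroups of codimension one \cite{Mj12}, and line patterns in free groups \cite{CMac}, where rigidity is generic \cite{CMan}. Two points cannot separate a sphere of dimension at least two. To our knowledge, no case of Question \ref{motivation} was known for a closed geodesic in a closed negatively curved manifold whose universal cover is not quasi-isometric to a symmetric space.

In this paper we answer (a) for generic patterns in \textbf{every} one-ended hyperbolic group. Let $\partial^2G$ be the space of unordered pairs of distinct boundary points. An element $w$ of infinite order has a \emph{pole-pair} $\ell_w=\{w^+,w^-\}\in\partial^2G$, and we write $PP(G,w)$ for $PP(G,\langle w\rangle)$. A group of homeomorphisms of $\partial G$ is \emph{uniform} if its elements are boundary maps of quasi-isometries with common constants. A subgroup $H$ is \emph{almost malnormal} if $H\cap gHg^{-1}$ is finite for all $g\notin H$. The stabilizer of $\ell_w$ is an example.

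\begin{theorem}\label{main}
Let $G$ be a one-ended hyperbolic group. There is an open dense $G$-invariant set $\OO\subset\partial^2G$ with the following property. Let $H$ be an almost malnormal quasiconvex subgroup of infinite index whose limit set contains a pair from $\OO$. Then:
\begin{enumerate}
\item $PP(G,H)$ is uniform.
\item $G$ acts geometrically on a connected locally finite graph $Y$ in which every pattern-preserving quasi-isometry is at bounded distance from an automorphism.
\item If $q\colon G'\to G$ pairs $(G',H')$ with $(G,H)$, then $G'$ also acts geometrically on $Y$, and $q$ is the identity of $Y$ up to bounded error.
\end{enumerate}
In particular, this applies to the pattern of every $w$ with $\ell_w\in\OO$.
\end{theorem}

A random element of $G$ satisfies the hypothesis with probability tending to one (Corollary \ref{random}). For manifolds we obtain a generic form of Schwartz's theorem in variable curvature.

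\begin{theorem}\label{manifolds}
Let $M$ be a closed negatively curved manifold of dimension $n\geq3$, and let $G=\pi_1M$. Among the closed geodesics $w$ of length at most $t$, the proportion with $\ell_w\in\OO$ tends to $1$ as $t\to\infty$. For each such $w$, and more generally for each $H$ as in Theorem \ref{main}, the group $G$ has finite index in $PP(G,H)$, and Question \ref{motivation}(b) has an affirmative answer.
\end{theorem}

Commensurations are understood modulo finite normal subgroups. The finite index statement uses the Hilbert--Smith theorem for $S^{n-1}$. This is classical for $n=3$ \cite{MZ}, is due to Pardon for $n=4$ \cite{Pa}, and is proved in all dimensions in the recent preprint \cite{OAI}. Nothing else in the paper depends on it.

With a stronger notion of genericity, we can identify the pattern-preserving group exactly, for every $G$. Let $\mu_w$ be the counting measure on the orbit $G\ell_w$. Multiples of these measures are dense in the space of geodesic currents \cite{Bon}.

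\begin{theorem}\label{exact}
Let $G$ be a one-ended hyperbolic group. There is an open dense cone $\UU$ of geodesic currents such that $PP(G,w)=\Gb$ whenever $\mu_w\in\UU$. For these $w$, Question \ref{motivation}(b) has an affirmative answer.
\end{theorem}

As an application, let $G_1,G_2$ be non-isomorphic torsion-free one-ended hyperbolic groups with no cut pairs in their boundaries. We show that for generic $w_1,w_2$, every torsion-free group quasi-isometric to $G_1*_{w_1=w_2}G_2$ embeds in it with finite index (Theorem \ref{amalgam}). Earlier rigidity theorems for graphs of groups of this kind, such as those in \cite{BiMj,Bi,MSSW,SW}, take the vertex groups to be lattices or virtually free groups.

We do not settle Question \ref{motivation} for patterns that miss $\OO$. Some patterns must be excluded, as simple closed curves on a surface show.

\subsection{Outline and Sketch}

\noindent\textbf{Outline:} Section 2 recalls the geometry of the boundary, defines dense patterns and currents, and shows that density is generic. Section 3 contains the main estimate. Section 4 proves Theorems \ref{main} and \ref{exact}. Section 5 treats random elements, manifolds and amalgams.

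\smallskip
\noindent\textbf{Sketch of Proof:} Let $f$ be the boundary map of a pattern-preserving quasi-isometry.\\
1) For large $p$, the sum $\sum_{L\in\LL_H}(\diam fL)^p$ is finite. It does not depend on $f$, since $f$ only permutes the terms.\\
2) The \emph{gap} of $f$ at a ball measures how far $f$ can pull apart two connected sets of comparable size meeting that ball.\\
3) If the pattern is dense, a gap is either accounted for by one of the terms in (1), or reappears in a great many smaller balls.\\
4) Quasisymmetry prevents the second alternative from continuing forever. Its constants drop out, and the sum of the $p$-th powers of all gaps is bounded independently of $f$.\\
5) A sequence that is not equicontinuous would produce a definite gap at more and more scales. Hence $PP(G,H)$ acts properly on triples.

\smallskip
The idea of placing an invariant mass on a countable family of sets goes back to Schramm's transboundary extremal length \cite{Schr}. It was used for rigidity of carpets by Bonk and Merenkov \cite{BMe}. Cashen and Macura \cite{CMac} count the lines of a pattern crossing a cut. The sum in (4) is modelled on the $\ell_p$ and Besov energies of Bourdon and Pajot \cite{BP}, which Bourdon \cite{Bou} used to characterize quasi-M\"obius maps. The new ingredient is the descent in (3) and (4).

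\section{Preliminaries}

Throughout, $G$ is a one-ended hyperbolic group with a finite symmetric generating set $S$ containing $1$. We give $Z=\partial G$ a visual metric $d$ of diameter $1$. Balls $B(z,r)$ are open, and $d(A,B)$ is the infimum of the distances between points of $A$ and points of $B$. The group $\Homeo(Z)$ has the uniform topology, and $\partial^3G$ is the space of distinct triples.

\medskip
\noindent\textbf{Boundaries}\\
We use five standard facts.

\smallskip
\noindent(B1) There are $D>0$ and a measure on $Z$ giving each ball of radius $r\leq1$ mass comparable to $r^D$ \cite{Co}. Hence, for $t\geq1$, an $r$-separated set meets a ball of radius $tr$ in $O(t^D)$ points. We fix
$$p=D+1.$$

\noindent(B2) The space $Z$ is connected and has no cut point \cite{BeM,Bow,Swa}. There is $\Lambda$ such that any $x,y\in Z$ lie in a connected set of diameter at most $\Lambda d(x,y)$ \cite{BK}. Consequently every $A\subset Z$ lies in a connected set of diameter at most $2\Lambda\diam A$.

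\smallskip
\noindent(B3) There is $\lambda\geq1$ such that for every $z\in Z$ and $0<r\leq1$, some $g\in G$ satisfies
$$\lambda^{-1}d(gx,gy)\ \leq\ \frac{r\,d(x,y)}{(r+d(x,z))(r+d(y,z))}\ \leq\ \lambda\, d(gx,gy)\qquad(x,y\in Z).$$
Indeed, if $d(x,y)\asymp a^{-(x|y)_1}$, take $v=g^{-1}$ on a ray from $1$ to $z$ with $a^{-|v|}\asymp r$. Then $a^{-(x|v)_1}\asymp r+d(x,z)$, and $(x|y)_v$ differs by a bounded amount from $(x|y)_1+|v|-(x|v)_1-(y|v)_1$.

\smallskip
\noindent(B4) A quasi-isometry of $G$ is determined up to bounded distance by its boundary map $f$. This map is quasisymmetric \cite{BS}. In particular there is $\kappa=\kappa(f)\geq1$ such that $d(x,z)\leq4d(y,z)$ implies $d(fx,fz)\leq\kappa\,d(fy,fz)$.

\smallskip
\noindent(B5) The action of $G$ on $\partial^3G$ is properly discontinuous and cocompact. Pole-pairs are dense in $\partial^2G$, and two pole-pairs are equal or disjoint. Every non-empty open $G$-invariant subset of $\partial^2G$ is dense \cite[8.2]{Gr87}.

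\medskip
\noindent\textbf{Patterns and Currents}\\
Let $\KK$ be the space of compact subsets of $Z$ with at least two points, in the Hausdorff topology. The sets $\KK_c=\{L:\diam L\geq c\}$, $c>0$, are compact and exhaust $\KK$. A \emph{current} is a $G$-invariant Radon measure on $\KK$ (a subset current, in the terminology of \cite{KN}). Currents carry the weak-$*$ topology. A \emph{geodesic current} is one supported on $\partial^2G\subset\KK$. We write $\Stab(\mu)$ for the group of boundary maps of quasi-isometries that preserve $\mu$.

A \emph{pattern} is a $G$-invariant subset $\LL\subset\KK$ meeting each $\KK_c$ in a finite set. We identify it with its counting measure. If $H$ is infinite and quasiconvex, then $\LL_H$ is a pattern \cite{GMRS,Mj08}, and $\Stab(\LL_H)=PP(G,H)$. If $H$ is also almost malnormal, then distinct members of $\LL_H$ are disjoint \cite{GMRS}.

\begin{defn}
A current is \textbf{$\epsilon$-dense} if for all $x,y,\xi\in Z$ its support contains a set $L$ with
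$$d(x,L)<\epsilon,\qquad d(y,L)<\epsilon,\qquad \xi\notin L.$$
\end{defn}

A geodesic current with full support in $\partial^2G$ is $\epsilon$-dense for every $\epsilon$. The definition refers to one scale only, but invariance transports it to all scales.

\begin{lemma}\label{scales}
Let $\epsilon\leq1/(4\lambda)$ and let $\mu$ be $\epsilon$-dense. There are a neighborhood $\NN$ of $\mu$ and positive constants $m,T,M_0$ such that every $\nu\in\NN$ satisfies the following.
\begin{enumerate}
\item For $z\in Z$, $0<r\leq1$ and $x,y\in B(z,r)$,
$$\nu\{L\subset B(z,Tr):\ d(x,L)<8\lambda\epsilon r,\ d(y,L)<8\lambda\epsilon r\}\geq m.$$
\item $\int(\diam L)^p\,d\nu(L)\leq M_0$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof:} The conditions defining density are open. By compactness of $Z^3$, there are $\delta>0$ and finitely many open sets $\WW_i\subset\KK$ of positive $\mu$-measure with this property: for all $x,y,\xi$, one of the $\WW_i$ consists of sets $L$ with $d(x,L)<\epsilon$, $d(y,L)<\epsilon$ and $d(\xi,L)>\delta$. Put $c=1/(16\lambda)$. Choose $m$ and $\NN$ so that $\nu(\WW_i)\geq m$ for all $i$ and $\nu(\KK_c)\leq\mu(\KK_c)+1$ whenever $\nu\in\NN$.

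(1) Take $g$ as in (B3) and a point $z^*$ with $d(z,z^*)\geq1/2$. Let $\WW_i$ be the set attached to $gx,gy,gz^*$. It suffices to check that every $L\in g^{-1}\WW_i$ has the required properties.

Some $x'\in L$ has $d(gx,gx')<\epsilon$. By (B3),
$$d(x,x')<2\lambda\epsilon\,(2r+d(x,x')),$$
so $d(x,x')<8\lambda\epsilon r$. The same holds for $y$. For any $u\in L$, (B3) also gives
$$\delta<d(gu,gz^*)\leq\frac{2\lambda r}{r+d(u,z)}.$$
Thus $L\subset B(z,Tr)$ with $T=2\lambda/\delta$.

(2) Let $r=2^{-k}$, $k\geq0$. A set $L$ with $r/4<\diam L\leq r/2$ lies in $B(z,r)$ for some $z$ in a fixed maximal $r/2$-separated set. The element $g$ of (B3) for $z$ and $r$ moves $L$ into $\KK_c$. By (B1), these sets $L$ have total measure $O(2^{kD})\,\nu(\KK_c)$. Sets of diameter greater than $1/2$ lie in $\KK_c$ already. Since $p>D$, summing over $k$ proves (2). $\Box$

\begin{lemma}[Density is Generic]\label{generic}
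For every $\epsilon>0$ there is an open dense $G$-invariant set $\OO\subset\partial^2G$ with the following property. If $H$ is almost malnormal, quasiconvex and of infinite index, and its limit set contains a pair from $\OO$, then $\LL_H$ is $\epsilon$-dense.
\end{lemma}

\noindent\textbf{Proof:} Cover $Z$ by finitely many balls $B_i$ of radius $\epsilon/4$. Choose $g_i\in G$ so that for each $s\in S$, every point of $Z$ is within $\epsilon/2$ of $sg_iB_i$. A high power of an element with repelling pole in $B_i$ will do. Choose $\theta<\epsilon/2$ so that $d(a,b)<\theta$ implies $d(sg_ia,sg_ib)<\epsilon/2$ for all $i$ and $s$.

Now cover $Z$ by finitely many non-empty open sets $U_j$ of diameter less than $\theta$. Let $\WW_{jk}$ be the set of pairs with one point in $U_j$ and the other in $U_k$. Put $\OO=\bigcap_{j,k}G\WW_{jk}$. This set is open and dense by (B5). For $H$ as in the statement, any two points of $Z$ are within $\theta$ of a common member of $\LL_H$.

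Distinct members of $\LL_H$ are disjoint. So it is enough to find, for given $x,y$, two distinct members within $\epsilon$ of both points. Suppose there is only one, say $L$, and let $x\in B_i$. For $a\in B_i$, a member within $\theta$ of both $a$ and $y$ must be $L$. Thus every point of $B_i$ is within $\theta$ of $L$. It follows that every point of $Z$ is within $\epsilon$ of $sg_iL$, and hence $sg_iL=L$ for all $s\in S$. As $1\in S$, the set $L$ is $G$-invariant, so $L=Z$. This is impossible for a quasiconvex subgroup of infinite index. $\Box$

\section{Gaps and the Descent Lemma}

\subsection{Gaps}
By (B1) there is $C_1$ such that, for every $r$, an $r$-separated set meets a ball of radius $4r$ in at most $C_1$ points. Fix an integer $N\geq2$ and constants $\rho,\epsilon_0$ with
\begin{equation}\label{constants}
\frac{2\cdot3^pC_1}{N-1}\leq\frac12,\qquad \rho=\frac1{20N},\qquad \epsilon_0=\frac{\rho}{24\lambda}.
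\end{equation}
These depend only on $G$ and the visual metric. For $n\geq1$ let $V_n$ be a maximal $\rho^n$-separated subset of $Z$. We regard the $V_n$ as disjoint index sets.

\begin{defn}
A connected set $E\subset Z$ is \textbf{large at} $v\in V_n$ if it meets $B(v,2\rho^n)$ and $\diam E\geq\rho^n$. The \textbf{gap} of a homeomorphism $f$ at $v$ is
$$\gamma_f(v)=\sup\{d(fE,fF):\ E\text{ and }F\text{ are large at }v\}.$$
We put $I_n(f)=\sum_{v\in V_n}\gamma_f(v)^p$.
\end{defn}

The next lemma is the only place where we use that $f$ comes from a quasi-isometry. The size of the bound will not matter.

\begin{lemma}\label{apriori}
If $f$ is the boundary map of a quasi-isometry, then $\sup_nI_n(f)<\infty$.
\end{lemma}

\noindent\textbf{Proof:} Put $r=\rho^n$ and $\delta_v=\diam fB(v,2r)$ for $v\in V_n$. Then $\gamma_f(v)\leq\delta_v\leq1$. If $y\notin B(v,r/2)$, then (B4) gives $\delta_v\leq2\kappa\,d(fy,fv)$. So $fB(v,r/2)$ contains the ball $B(fv,\delta_v/2\kappa)$. These balls are therefore disjoint. By (B1), $\sum_{v\in V_n}\delta_v^D$ is bounded in terms of $\kappa$ alone. $\Box$

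\smallskip
For the rest of this section, $\mu$ is an $\epsilon_0$-dense current, and $\NN,m,T,M_0$ are given by Lemma \ref{scales} with $\epsilon=\epsilon_0$. For $v\in V_n$ let
$$\AAA(v)=\{L\in\KK:\ L\subset B(v,3T\rho^n),\ \diam L\geq\rho^{n+1}\}.$$

\begin{lemma}[Descent Lemma]\label{descent}
For every $f\in\Homeo(Z)$, $\nu\in\NN$ and $n\geq1$,
$$I_n(f)\ \leq\ \frac12\,I_{n+1}(f)+\frac{(6\Lambda)^p}{m}\sum_{v\in V_n}\int_{\AAA(v)}(\diam fL)^p\,d\nu(L).$$
\end{lemma}

\noindent\textbf{Proof:} Write $r=\rho^n$, $s=\rho r$ and $\gamma=\gamma_f$. Fix $v\in V_n$ and sets $E,F$ that are large at $v$. Put
$$J(v)=\sum_{u\in V_{n+1}\cap B(v,4r)}\gamma(u)^p.$$

\noindent\textbf{Step 1: Choosing two places with small gap.}\\
Pick $e_0\in E\cap B(v,2r)$. Since $E$ is connected and $\diam E\geq r$, it contains points at every distance less than $r/2$ from $e_0$. As $10Ns=r/2$, we may choose $e_i\in E$ with $d(e_0,e_i)=10is$ for $0\leq i<N$. These $N$ points are $10s$-separated and lie in $B(v,3r)$. Choose $u_i\in V_{n+1}$ with $d(u_i,e_i)<s$. The $u_i$ are distinct and lie in $B(v,4r)$. Choose $e'_j\in F$ and $u'_j\in V_{n+1}$ in the same way.

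Some $i$ has $\gamma(u_i)^p\leq J(v)/N$. At most one $j$ has $d(e_i,e'_j)<5s$. Hence we can fix $i$ and $j$ with
$$d(e_i,e'_j)\geq5s,\qquad \gamma(u_i)^p\leq\frac{J(v)}{N-1},\qquad \gamma(u'_j)^p\leq\frac{J(v)}{N-1}.$$

\noindent\textbf{Step 2: Joining them by the pattern.}\\
Apply Lemma \ref{scales}(1) to the points $e_i,e'_j$ of $B(v,3r)$, noting that $8\lambda\epsilon_0\cdot3r=s$. We obtain a family of sets $L\subset B(v,3Tr)$, of $\nu$-measure at least $m$, with $d(e_i,L)<s$ and $d(e'_j,L)<s$. Each has diameter at least $3s$, so it belongs to $\AAA(v)$.

Let $L$ be one of them. By (B2), its \emph{image} $fL$ lies in a connected set $K'$ with $\diam K'\leq2\Lambda\diam fL$. Then $K=f^{-1}K'$ is connected and contains $L$. So $K$ is large at both $u_i$ and $u'_j$. Also $E$ is large at $u_i$, and $F$ is large at $u'_j$. Therefore
$$d(fE,fF)\leq d(fE,fK)+\diam K'+d(fK,fF)\leq\gamma(u_i)+2\Lambda\diam fL+\gamma(u'_j).$$

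\noindent\textbf{Step 3: Summing.}\\
Raise this to the power $p$ and average over the family of sets $L$. The resulting bound does not involve $E$ or $F$, so
$$\gamma(v)^p\leq\frac{2\cdot3^p}{N-1}J(v)+\frac{(6\Lambda)^p}{m}\int_{\AAA(v)}(\diam fL)^p\,d\nu(L).$$
Each $u\in V_{n+1}$ occurs in $J(v)$ for at most $C_1$ points $v\in V_n$. Summing over $v$ and using \eqref{constants} proves the lemma. $\Box$

\begin{prop}\label{energy}
There is $A<\infty$ such that $\sum_{n\geq1}I_n(f)\leq A$ for all $\nu\in\NN$ and all $f\in\Stab(\nu)$.
\end{prop}

\noindent\textbf{Proof:} Write Lemma \ref{descent} as $I_n\leq\frac12I_{n+1}+a_n$. Iterating gives
$$I_n\leq2^{-l}I_{n+l}+\sum_{k<l}2^{-k}a_{n+k}.$$
By Lemma \ref{apriori}, the first term tends to $0$ as $l\to\infty$. Hence $\sum_nI_n\leq2\sum_na_n$.

If $L\in\AAA(v)$ with $v\in V_n$, then $\rho^{n+1}\leq\diam L\leq6T\rho^n$. For a given $L$ this leaves boundedly many $n$, and by (B1) boundedly many $v$ for each $n$. So each $L$ lies in at most $C_2$ of the families $\AAA(v)$, where $C_2$ depends only on $G$ and $T$. Since $f$ preserves $\nu$,
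$$\sum_na_n\leq\frac{(6\Lambda)^pC_2}{m}\int(\diam fL)^p\,d\nu=\frac{(6\Lambda)^pC_2}{m}\int(\diam L)^p\,d\nu.$$
The last integral is at most $M_0$. $\Box$

\subsection{From Gaps to Compactness}

\begin{cor}\label{close}
Let $\nu\in\NN$, $f\in\Stab(\nu)$ and $1\leq k\leq l$. If $E,F$ are connected sets of diameter at least $\rho^k$ and $d(E,F)<\rho^l$, then
$$d(fE,fF)^p\leq\frac{A}{l-k+1}.$$
\end{cor}

\noindent\textbf{Proof:} Choose $e\in E$ with $d(e,F)<\rho^l$. For each $n$ with $k\leq n\leq l$, both sets are large at a point of $V_n$ nearest to $e$. Thus $I_n(f)\geq d(fE,fF)^p$ for these $n$. $\Box$

\begin{prop}\label{compact}
For every compact $\TT\subset\partial^3G$, the set
$$\CC=\Big\{f\in\bigcup_{\nu\in\NN}\Stab(\nu):\ f\TT\cap\TT\neq\emptyset\Big\}$$
is relatively compact in $\Homeo(Z)$.
\end{prop}

\noindent\textbf{Proof:} As $\CC=\CC^{-1}$, it suffices by Arzel\`a--Ascoli to prove equicontinuity. Suppose this fails. Then there are $f_k\in\CC$ and points $x_k,y_k\to z$ such that $f_kx_k$ and $f_ky_k$ have distinct limits. Pass to a subsequence so that the graphs of the $f_k$ converge in the Hausdorff topology to a closed set $R\subset Z\times Z$. Define closed sets
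$$\Sigma=\{a:(z,a)\in R\},\qquad\Theta=\overline{\{a:(z',a)\in R\text{ for some }z'\neq z\}}.$$
Since each $f_k$ is onto, $Z=\Sigma\cup\Theta$.

The set $\Sigma$ has at least two points, by the choice of $x_k$ and $y_k$. So does $\Theta$. Indeed, the condition $f_k\TT\cap\TT\neq\emptyset$ yields $(t_i,\tau_i)\in R$ for $i=1,2,3$, with the $t_i$ distinct and the $\tau_i$ distinct, and at least two of the $t_i$ differ from $z$. As $Z$ is connected and has no cut point, $\Sigma\cap\Theta$ contains two distinct points $a_1,a_2$.

By (B2), these have connected neighborhoods $U_1,U_2$ with $d(U_1,U_2)>0$. Since $a_i\in\Sigma$, the connected sets $f_k^{-1}U_i$ contain points converging to $z$. Since $a_i\in\Theta$, they also contain points converging to a point other than $z$. So the diameters of $f_k^{-1}U_1$ and $f_k^{-1}U_2$ are eventually bounded below, while the distance between them tends to $0$. Corollary \ref{close} now forces $d(U_1,U_2)=0$, a contradiction. $\Box$

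\section{Pattern Rigidity}

Fix a compact set $\TT\subset\partial^3G$ with $G\TT=\partial^3G$, and a triple $t_0\in\TT$.

\subsection{Dense Currents}

\begin{theorem}\label{currents}
Let $\mu$ be an $\epsilon_0$-dense current. Then $P=\Stab(\mu)$ is uniform. It is a closed, locally compact subgroup of $\Homeo(Z)$, it acts properly on $\partial^3G$, and it contains $\Gb$ as a discrete cocompact subgroup.
\end{theorem}

\noindent\textbf{Proof:} Let $\overline P$ be the closure of $P$. It preserves $\mu$. Applying Proposition \ref{compact} to compact neighborhoods of compact sets shows that $\overline P$ acts properly on $\partial^3G$. In particular it is locally compact, and
$$\CC=\{f\in\overline P:f\TT\cap\TT\neq\emptyset\}$$
is compact and symmetric.

For $f\in\overline P$ and $g\in G$, choose $q_f(g)\in G$ with $q_f(g)^{-1}fg\,t_0\in\TT$. Then
\begin{equation}\label{cocycle}
c_f(g):=q_f(g)^{-1}fg\in\CC.
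\end{equation}
Taking $g=1$ shows that $\overline P=\Gb\CC$. For $s\in S$, we have the following identities of homeomorphisms:
$$q_f(g)^{-1}q_f(gs)=c_f(g)\,s\,c_f(gs)^{-1},\qquad q_{f^{-1}}(q_f(g))^{-1}g=c_{f^{-1}}(q_f(g))\,c_f(g).$$
Both right-hand sides lie in the compact set $\CC S\CC$. By (B5), only finitely many elements of $G$ act as members of this set. So $q_f$ and $q_{f^{-1}}$ are Lipschitz and coarsely inverse to each other, with constants independent of $f$.

It remains to identify the boundary map of $q_f$. For any triples $t_k\in\TT$, a sequence $g_k\in G$ converges to $z\in Z$ if and only if the two coordinates of $g_kt_k$ nearest to $z$ converge to $z$. By \eqref{cocycle}, $fg_kt_0\in q_f(g_k)\TT$. Hence $g_k\to z$ implies $q_f(g_k)\to fz$. Thus $f=\partial q_f$, and $\overline P=P$ is uniform. $\Box$

\begin{cor}\label{criterion}
A group $Q\supset\Gb$ of boundary maps of quasi-isometries is uniform if and only if it preserves a geodesic current of full support.
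\end{cor}

\noindent\textbf{Proof:} Sufficiency is a case of Theorem \ref{currents}. Conversely, if $Q$ is uniform, its closure $\overline Q$ is locally compact and contains $\Gb$ as a cocompact lattice. Take any geodesic current $\mu$ of full support, for instance a convergent positive combination of all the $\mu_w$. Average $f_*\mu$ over the invariant probability measure on $\overline Q/\Gb$. The result is $Q$-invariant and has full support. It is Radon because $f$ may be taken in a compact set. $\Box$

\subsection{Pattern Rigidity: Generic Patterns}
Let $\OO$ be the set given by Lemma \ref{generic} for $\epsilon=\epsilon_0$. Theorem \ref{main} follows from that lemma and the next statement, which needs no malnormality and allows several orbits of limit sets.

\begin{theorem}\label{patterns}
Let $\LL$ be an $\epsilon_0$-dense pattern and $P=\Stab(\LL)$. Then $P$ is uniform and totally disconnected, and conclusions (2) and (3) of Theorem \ref{main} hold for $\LL$. If $P$ is discrete, then $\Gb$ has finite index in $P$, and every quasi-isometry pairing a pattern of another group $G'$ with $\LL$ is induced by a commensuration.
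\end{theorem}

\noindent\textbf{Proof:} Uniformity is Theorem \ref{currents}. Since $\LL$ is discrete in $\KK$, the stabilizer in $P$ of each $L\in\LL$ is an open subgroup. By Lemma \ref{scales}(1), every point of $Z$ is a limit of members of $\LL$. So these stabilizers have trivial intersection, and $P$ is totally disconnected.

By van Dantzig's theorem, $P$ has a compact open subgroup $U$. As $P=\Gb\CC$ is compactly generated, $P/U$ is the vertex set of a connected locally finite graph $Y$ on which $P$ acts by automorphisms \cite{KM}. Every discrete cocompact subgroup of $P$ acts geometrically on $Y$. In particular, $g\mapsto gU$ is a quasi-isometry $G\to Y$. By \eqref{cocycle}, the vertex $fgU=q_f(g)c_f(g)U$ is at uniformly bounded distance from $q_f(g)U$. So $q_f$ is close to the automorphism $f$ of $Y$, which proves (2).

Let $q\colon G'\to G$ pair a pattern of $G'$ with $\LL$. Conjugation by $\partial q$ gives a homomorphism $\iota\colon G'\to P$. The resulting action of $G'$ on $\partial^3G$ is properly discontinuous and cocompact, and the action of $P$ is proper. So $\iota$ has finite kernel and discrete cocompact image, and $G'$ acts geometrically on $Y$. The boundary map of the orbit map $G'\to Y$ is $\iota$-equivariant, as is $\partial q$. The two maps agree on attracting poles, and hence everywhere. This proves (3).

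If $P$ is discrete, its cocompact subgroups $\Gb$ and $\iota(G')$ have finite index, and so does their intersection. Thus $\iota$ restricts to a commensuration, whose boundary map is $\partial q$. $\Box$

\subsection{Patterns without Extra Symmetries}
To prove Theorem \ref{exact}, we construct currents with no symmetries beyond $\Gb$, and then show that this property survives perturbation.

We first note that a non-trivial $t\in\Gb$ has nowhere dense fixed set. Suppose $t$ fixes an open set $U\neq\emptyset$ pointwise, and let $g$ have its repelling pole in $U$. The conjugates $g^ktg^{-k}$ eventually fix any given compact subset of $Z\setminus\{g^+\}$ pointwise. By (B5) they take only finitely many values, so one of them is trivial. Hence $t$ is trivial.

\begin{lemma}\label{inner}
Suppose $f\in\Homeo(Z)$ satisfies $f(G\ell)=G\ell$ for every pole-pair $\ell$. Then $f\in\Gb$.
\end{lemma}

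\noindent\textbf{Proof:} Fix $\alpha\in G$ of infinite order. After composing with an element of $G$, we may assume that $f\ell_\alpha=\ell_\alpha$. The stabilizer $H$ of $\ell_\alpha$ in $G$ acts properly discontinuously on $\Omega=Z\setminus\ell_\alpha$.

\smallskip
\noindent\textbf{Claim.} \emph{If $\ell_\beta\notin G\ell_\alpha$, then $f\ell_\beta\in H\ell_\beta$.}

\smallskip
Put $w_k=\alpha^k\beta^k$. Let $\sigma_k$ be the $w_k$-periodic broken line through
$$1,\ \alpha,\ \dots,\ \alpha^k,\ \alpha^k\beta,\ \dots,\ \alpha^k\beta^k.$$
The poles of $\alpha$ and $\beta$ are distinct. By the local-to-global principle, $\sigma_k$ is a quasigeodesic for large $k$, with constants independent of $k$. Its ends form the pair $\ell_{w_k}$, which converges to $\{\alpha^+,\beta^-\}$.

By hypothesis $f\ell_{w_k}=g_k\ell_{w_k}$ for some $g_k\in G$. These pairs converge to $f\{\alpha^+,\beta^-\}$, so the lines $g_k\sigma_k$ meet a fixed ball. A subsequence converges to a line that is straight or has a single corner. Hence $f\{\alpha^+,\beta^-\}$ is a translate of one of
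$$\ell_\alpha,\qquad\ell_\beta,\qquad\{\alpha^+,\beta^-\},\qquad\{\alpha^-,\beta^+\}.$$
The first two are impossible, because $f$ permutes the pole-pairs and $\{\alpha^+,\beta^-\}$ is not one.

So $f\{\alpha^+,\beta^-\}$ consists of a point of $h\ell_\alpha$ and a point of $h\ell_\beta$, for some $h\in G$. Now $f\alpha^+$ lies in $\ell_\alpha$, which is disjoint from $h\ell_\beta$. Hence $\ell_\alpha$ meets $h\ell_\alpha$, and $h\in H$. Also $f\beta^-\in h\ell_\beta$, so the pole-pairs $f\ell_\beta$ and $h\ell_\beta$ coincide. This proves the Claim.

\smallskip
The orbit $G\ell_\alpha$ is closed and discrete, so the pairs $\ell_\beta$ in the Claim are dense in $\partial^2G$. By proper discontinuity, $f\{x,y\}\in H\{x,y\}$ for all distinct $x,y\in\Omega$.

By the Baire category theorem, we can choose $x\in\Omega$ fixed by no non-trivial element of $\Gb$. Then $fx\in Hx$, for otherwise $fx\in Hy$ for all $y\in\Omega\setminus\{x\}$, and $\Omega$ would be countable. Composing with an element of $H$, we may assume $fx=x$. For $y\in\Omega\setminus Hx$, write $\{x,fy\}=\{hx,hy\}$ with $h\in H$. As $hy\neq x$, we have $hx=x$. So $h$ acts trivially and $fy=y$. Such points $y$ are dense, and $f$ is the identity. $\Box$

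\begin{lemma}\label{open}
Let $\mu$ be $\epsilon_0$-dense, and suppose that every homeomorphism preserving $\mu$ lies in $\Gb$. Then $\Stab(\nu)=\Gb$ for all $\nu$ close to $\mu$.
\end{lemma}

\noindent\textbf{Proof:} Let $c>0$ be a lower bound for the distances between the coordinates of triples in $\TT$. Since $\Gb$ is discrete, there is an open neighborhood $W$ of the identity in $\Homeo(Z)$ such that:
\begin{enumerate}
\item $WsW^{-1}\cap\Gb=\{s\}$ for each $s\in S$;
\item elements of $W$ move every point by less than $c$.
\end{enumerate}
Let $\CC$ be as in Proposition \ref{compact}. If $\nu_k\to\mu$ and $f_k\in\CC\cap\Stab(\nu_k)$, then a subsequence of the $f_k$ converges to a homeomorphism preserving $\mu$, and hence to an element of $\Gb$. So $\CC\cap\Stab(\nu)\subset\Gb W$ for all $\nu\in\NN$ close to $\mu$. For such $\nu$ it follows that $\Stab(\nu)\subset\Gb W$, since every element of $\Stab(\nu)$ has a left $G$-translate in $\CC$.

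Let $f\in\Stab(\nu)$. For $g\in G$, choose $q(g)\in\Gb$ with $q(g)^{-1}fg\in W$. Then $q(g)^{-1}q(gs)\in WsW^{-1}$, so $q(gs)=q(g)s$ by (1). Hence $q(g)=q(1)g$, and $h=q(1)^{-1}f$ satisfies $g^{-1}hg\in W$ for every $g\in G$.

Suppose $hz\neq z$. Since $G\TT=\partial^3G$, some $g$ has $d(g^{-1}z,g^{-1}hz)\geq c$. This contradicts (2). So $h$ is the identity and $f\in\Gb$. $\Box$

\smallskip
\noindent\textbf{Proof of Theorem \ref{exact}:} Let $\UU$ be the interior, in the space of geodesic currents, of the set of $\nu$ with $\Stab(\nu)=\Gb$. It is an open cone. We show that it is dense.

Let $\mu_0$ be a geodesic current, and let $G\ell_{w_1},G\ell_{w_2},\dots$ be the distinct orbits of pole-pairs. Put $\mu=\mu_0+\sum_ic_i\mu_{w_i}$ with $c_i>0$. If the $c_i$ are small enough, then $\mu$ is a geodesic current of full support, as close to $\mu_0$ as we wish. We can also arrange that the masses $\mu\{\ell_{w_i}\}$ are distinct from one another and from the masses of the countably many atoms of $\mu_0$.

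A homeomorphism preserving $\mu$ then preserves each $G\ell_{w_i}$, so it lies in $\Gb$ by Lemma \ref{inner}. By Lemma \ref{open}, $\mu\in\UU$.

Finally, suppose $\mu_w\in\UU$ and $q$ pairs $(G',H')$ with $(G,\langle w\rangle)$. Then $\partial q$ conjugates $G'$ into $PP(G,w)=\Gb$. The image is cocompact on triples, so it has finite index. $\Box$

\section{Consequences and Questions}

\subsection{Random Elements and Variable Curvature}

\begin{cor}\label{random}
Let $w_n$ be the position at time $n$ of a random walk on $G$ whose steps generate $G$ as a semigroup. With probability tending to $1$, the element $w_n$ has infinite order and $\ell_{w_n}\in\OO$. So Theorem \ref{main} applies to its pattern.
\end{cor}

\noindent\textbf{Proof:} The walk and the reflected walk converge almost surely to $Z$. Their hitting measures $\omega$ and $\check\omega$ are non-atomic and have full support \cite{Ka00}. The product $\omega\times\check\omega$ is $G$-ergodic \cite{Ka03}, so it gives full measure to the non-empty open invariant set $\OO$.

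Write $w_n=a_nb_n$, where $a_n$ is the product of the first $\lfloor n/2\rfloor$ steps. In the compactification $G\cup Z$, with probability tending to $1$, the point $w_n$ is close to $a_n$ and $w_n^{-1}$ is close to $b_n^{-1}$. As $a_n$ and $b_n$ are independent, $(w_n,w_n^{-1})$ converges in law to $\omega\times\check\omega$. An element $w$ such that $w$ and $w^{-1}$ are sufficiently close to two given distinct boundary points has infinite order, with poles close to those points. So $\ell_{w_n}$ has the same limit law. Since $\OO$ is open, the result follows. $\Box$

\smallskip
\noindent\textbf{Proof of Theorem \ref{manifolds}:} The set $\OO$ corresponds to a non-empty open subset of the unit tangent bundle of $M$, invariant under the geodesic flow. The measure of maximal entropy is ergodic and fully supported, so it gives this subset full measure. It is also the limit of the averages of the probability measures on closed geodesics of length at most $t$ \cite{Bowen}. The first assertion follows, as the subset is open.

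By Theorems \ref{currents} and \ref{patterns}, $PP(G,H)$ is a second countable, locally compact, totally disconnected group acting faithfully and continuously on $Z\cong S^{n-1}$. The Hilbert--Smith theorem \cite{MZ,Pa,OAI} states that a second countable locally compact group acting faithfully and continuously on a connected manifold is a Lie group. So $PP(G,H)$ is discrete, and the last part of Theorem \ref{patterns} applies. $\Box$

\subsection{Quasi-isometric Rigidity}

\begin{theorem}\label{amalgam}
Let $G_1,G_2$ be non-isomorphic torsion-free one-ended hyperbolic groups whose boundaries cannot be disconnected by removing two points. Let $w_i\in G_i$ be non-trivial elements that are not proper powers, and put $\Gamma=G_1*_{w_1=w_2}G_2$. Let $\Gamma'$ be a finitely generated torsion-free group quasi-isometric to $\Gamma$.
\begin{enumerate}
\item Suppose each $G_i$ has finite index in $PP(G_i,w_i)$, as in Theorem \ref{manifolds}. Then $\Gamma'$ acts cocompactly on the Bass--Serre tree of $\Gamma$, with cyclic edge stabilizers and with vertex stabilizers commensurable to $G_1$ or $G_2$.
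\item Suppose $PP(G_i,w_i)=G_i$ for $i=1,2$, as in Theorem \ref{exact}. Then $\Gamma'$ is isomorphic to a finite index subgroup of $\Gamma$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof:} The group $\Gamma$ is hyperbolic \cite{BF}, with quasiconvex vertex groups. We use the standard description of its boundary (see \cite{Bow}). It consists of the limit sets $Z_v$ of the vertex groups, together with one point for each end of the Bass--Serre tree. The pair $Z_e$ belonging to an edge $e$ separates the parts of $\partial\Gamma$ that correspond to the two sides of $e$. Since $\langle w_i\rangle$ is malnormal, distinct $Z_u$ and $Z_v$ meet only if $u,v$ span an edge $e$, and then they meet in $Z_e$.

Let $A\subset\partial\Gamma$ be an infinite set that stays connected when at most two points are removed. Then $A\setminus Z_e$ lies on one side of each edge $e$. Orient $e$ toward that side. No vertex has two outgoing edges, and the edges cannot all point to an end, because $A$ is infinite. So they point to a vertex $v$, and $A\subset Z_v$. Thus the $Z_v$ are exactly the maximal sets of this kind, and $\Homeo(\partial\Gamma)$ acts on the tree.

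The group $\Gamma'$ acts on $\partial\Gamma$ as a uniform group, properly discontinuously and cocompactly on triples. The families $\{Z_v\}$ and $\{Z_e\}$ are $\Gamma'$-invariant, and each has only finitely many members of diameter above any given bound. So they have finitely many orbits, and the stabilizer of each member acts cocompactly on its join.

Edge stabilizers are therefore infinite cyclic. A vertex stabilizer $\Gamma'_v$ acts on $Z_v\cong\partial G_i$ by boundary maps of quasi-isometries, permuting the pairs $Z_e$ that lie in $Z_v$. This action is faithful, since it is properly discontinuous on triples and $\Gamma'$ is torsion-free. So $\Gamma'_v$ is a cocompact subgroup of $PP(G_i,w_i)$. This proves (1).

In case (2), no element of $\Gamma'$ exchanges the two types of vertices. Such an element would conjugate $PP(G_1,w_1)=G_1$ onto $PP(G_2,w_2)=G_2$. Restriction to $Z_v$ gives embeddings $\pi_v\colon\Gamma'_v\to\Gamma_v$ with finite index images.

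Let $e=[u,v]$ be an edge, with $\Gamma'_e=\langle c\rangle$ and $\Gamma_e=\langle w\rangle$. Then $\pi_u(c)=w^a$ and $\pi_v(c)=w^b$ for some integers $a,b$. The powers $c^k$ are boundary maps of quasi-isometries of $\Gamma$ with common constants. Considering the center of a fixed triple in $Z_u$, we see that the $k$-th of these moves $1$ to within bounded distance of $w^{ka}$. A triple in $Z_v$ gives the same conclusion for $w^{kb}$. Hence $a=b$.

Realize $\Gamma$ by a space $X$ made of classifying spaces $X_1,X_2$ for $G_1,G_2$, joined by an annulus. The quotient graph of groups for $\Gamma'$ is then realized by the finite covers of $X_1$ and $X_2$ corresponding to the groups $\pi_v(\Gamma'_v)$, with exactly one annulus attached to each elevation of the loops $w_i$. Since $a=b$, each annulus joins two elevations of equal degree, with matching orientations. This space is a finite cover of $X$. $\Box$

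\subsection{Questions}
The density assumption pays for the factor $3^pC_1$ that is lost at each step of the descent. A sparse pattern would require an estimate with no such loss, presumably with $p$ close to the conformal dimension of $Z$.

\begin{question}
Suppose $\partial G$ has no local cut points. Can one take $\OO=\partial^2G$ in Theorem \ref{main}?
\end{question}

This holds for real hyperbolic lattices by \cite{Sch,Bi}. Margolis, Shepherd, Stark and Woodhouse \cite{MSSW} ask whether the full quasi-isometry group of such a $G$ is uniform when $G$ is not a rank one lattice. Corollary \ref{criterion} shows that this is equivalent to the existence of a single invariant geodesic current of full support.

\begin{question}
Let $w_n$ be as in Corollary \ref{random}. Is $PP(G,w_n)=\Gb$ with probability tending to one?
\end{question}

\end{document}
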